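\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2.4cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{problem}[theorem]{Problem}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\polylog}{polylog}
\newcommand{\one}{\mathbf 1}
\newcommand{\ent}{\mathsf H}

\begin{document}
\title{\bf On Universal Posets and Ancestry Labels for Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Alstrup, Bille and Rauhe [\emph{SIAM J.\ Discrete Math.}\ 2005] proved that ancestry labels for $n$-vertex rooted trees need $\log n+\log\log n-O(1)$ bits. Dahlgaard, Knudsen and Rotbart [\emph{ICALP} 2015] proved that $\log n+2\log\log n+O(1)$ bits suffice.

We close this gap. The optimal length is $\log n+(\varphi+o(1))\log\log n$, where $\varphi=1.618\ldots$ is the golden ratio. We also show that the smallest poset containing every $n$-vertex rooted tree as an induced subposet has $n(\log n)^{\varphi+o(1)}$ elements.
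\end{abstract}

\section{Introduction}

A set $\mathcal L$ with a binary relation $\succeq$ is \emph{$n$-universal} if every rooted tree $T$ with at most $n$ vertices has a \emph{labelling} $\psi:V(T)\to\mathcal L$ in which $\psi(u)\succeq\psi(v)$ exactly when $u$ is an ancestor of $v$. Let $a^*(n)$ be the least size of an $n$-universal set. Let $a(n)$ be the least size when $\succeq$ must be a partial order, so $a^*(n)\le a(n)$. An \emph{ancestry labelling scheme} is a universal set of binary strings. Hence the optimal label length is $\log a^*(n)+O(1)$.

The problem of determining this length goes back to Kannan, Naor and Rudich~\cite{KNR}, who used $2\log n$ bits. Motivated by XML search, a series of papers (see \cite{AAKMR,TZ}) reduced this to $\log n+O(\sqrt{\log n})$. Fraigniaud and Korman~\cite{FK} then proved $a(n)=O(n\log^4n)$. The best previous bounds on $a^*(n)$, due to Alstrup, Bille and Rauhe~\cite{ABR} and to Dahlgaard, Knudsen and Rotbart~\cite{DKR}, are
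\begin{equation}\label{eq:old}
\Omega(n\log n)\le a^*(n)\le O(n\log^2 n).
\end{equation}
For comparison, the second-order term of the label length in trees is $O(1)$ for adjacency~\cite{ADK}, and was recently shown to be $\Theta((\log\log n)^2)$ for routing~\cite{GJL,Li}.

We determine the exponent in \eqref{eq:old}. Let $\varphi:=(1+\sqrt5)/2$.

\begin{theorem}\label{thm:lower}
$a^*(n)\ge n(\log n)^{\varphi-o(1)}$.
\end{theorem}

\begin{theorem}\label{thm:upper}
$a(n)\le n(\log n)^{\varphi+o(1)}$.
\end{theorem}

So the optimal ancestry labels have $\log n+(\varphi+o(1))\log\log n$ bits. Theorem~\ref{thm:lower} assumes nothing about the decoder. Theorem~\ref{thm:upper} concerns label length only, and we make no claim about decoding time.

Related to our problem is the work of Kaul, Kim, Kim and Wood~\cite{KKKW} on subgraph-universal graphs for trees, which builds on Chung and Graham~\cite{CG} and was improved in~\cite{BPP}. They embed a tree piece by piece so that the unused part of the host is always \emph{admissible}, that is, it belongs to a fixed small family. They gain by changing the host to suit this invariant, and they observe that the embedding realises all ancestor--descendant pairs of the recursion tree. For ancestry, our labels also form a fixed small family of sets. We replace intervals by a more economical family. Like their lower bound for interval-universal graphs, our lower bound is a recursion that gains something at every scale.

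Several ideas are borrowed. Rounded intervals come from \cite{FK,DKR}, and the spine decomposition comes from~\cite{FK}. That a family of sets can admit many more splittings than a family of intervals of the same size appears in Kane and Tao~\cite{KT}. Lemma~\ref{lem:coins} is a variant of the Erd\H{o}s--R\'enyi theorem on random subset sums~\cite{ER}. Incompatible size profiles are also used in Li's lower bound for routing~\cite{Li}.

\section{Preliminaries}

Logarithms are to base $2$ unless a base is shown. Throughout, $n$ is large, $h:=\log n$, and $\theta:=\varphi-1$. Thus $\theta\varphi=1$ and $\theta^2=1-\theta$. Every vertex is its own ancestor, and $n_u$ is the number of descendants of $u$.

Let $\ent$ be the binary entropy function, so $\binom m{pm}\le2^{m\ent(p)}$. We use
\begin{equation}\label{eq:ent}
\sum_{j\ge1}\ent(2^{-j})<3.2\qquad\text{and}\qquad \sum_{j\ge J}\ent(2^{-j})\ge2\ent(2^{-J}).
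\end{equation}
The first follows from $\ent(1/4)<0.82$ and from $\ent(p)\le p\log(e/p)$ for $p\le1/8$. The second follows from $\ent(p/2)\ge\ent(p)/2$.

\begin{lemma}\label{lem:coins}
Let $\beta=2^b$ be large and let $B=2^\beta$. There are $b+2$ \emph{designs}, one \emph{full} design with $\beta$ \emph{coins} and $b+1$ \emph{half} designs with $\beta/2$ coins each, and a set $Y\subseteq\mathbb Z_B$ with $0\in Y$ and $|Y|=2^{o(\beta)}$, such that the following hold.
\begin{enumerate}[label=\upshape(\alph*)]
\item Each coin has an integer size in $[B,2B)$. The total size of each design is divisible by $B$.
\item Let $P$ be a set of $\beta$ coins. For each design, prescribe half the number of its coins in $P$, rounded either way. Then every residue modulo $B$ is the sum of an element of $Y$ and the total size of a subset of $P$ with the prescribed numbers of coins.
\end{enumerate}
\end{lemma}
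\begin{proof}
In each design, choose the residues of all coins but the last independently and uniformly. The last is determined by (a). Let $g:=\lceil\beta^{2/3}\rceil$. Fix $P$ and list $\beta-g$ of its independent coins. Let $c_s$ be the probability that two independent uniform subsets of the first $s$ coins have equal sums modulo $B$. Then $c_s\ge2^{-s}$ and $c_{s+1}=(c_s+X_s)/2$, where $X_s\le c_s$ is the probability that the sums differ by the next coin.

Given the first $s$ coins, $X_s$ has mean $1/B\le2^{-g}c_s$. So $X_s>c_s/\beta$ happens for $g$ or more values of $s$ with probability at most $2^\beta(\beta2^{-g})^g$. There are only $2^{O(b\beta)}$ sets $P$. Hence we can fix the sizes so that $c_{\beta-g}\le e2^{2g}/B$ for every $P$. Adding the remaining coins of $P$ does not increase the collision probability.

A uniform subset has the prescribed numbers with probability $p\ge(\beta+1)^{-b-2}$. By Cauchy--Schwarz, such subsets have at least $p^2B/(e2^{2g})\ge B2^{-3g}$ distinct sums. Let $Y$ consist of $0$ and $\beta^22^{3g}$ random residues. Each of the $2^{O(b\beta)}$ requirements in (b) fails with probability at most $e^{-\beta^2}$.
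\end{proof}

\section{The Lower Bound}

Fix an $n$-universal set $\mathcal L$ and an integer $m\ge1$. Implied constants in this section may depend on $m$. With $F_1=F_2=1$ the first Fibonacci numbers, let $(\alpha_0,\omega_0):=(1,0)$ and $(\alpha_r,\omega_r):=(2F_{2r-1},2F_{2r})$ for $r\ge1$. Define
\[
q:=\lfloor h^{1/(\alpha_m+3)}\rfloor,\quad \Delta_r:=q^{\alpha_r},\quad w_r:=\frac{q^{\omega_r}}{\log^rh},\quad M:=q^{\alpha_m+2},\quad \eta:=\frac{\log^3h}{h},\quad \lambda:=\frac{h\log h}{\eta M}.
\]
Then $\eta M=o(1)$ and $\lambda\eta=O(q\log h)$. For $r<m$, the Fibonacci recurrence gives
\begin{equation}\label{eq:w}
w_{r+1}\le\frac{w_r\Delta_{r+1}}{\log h}\qquad\text{and}\qquad w_{r+1}\le\frac{\Delta_{r+1}^2}{\Delta_r\log h}.
\end{equation}
Let $J:=\lfloor h/(2\log h)\rfloor$ and $s_j:=M^j\lfloor n/(2M^J)\rfloor$.

\subsection{Random Atoms}

An \emph{atom} is a rooted tree with a distinguished path starting at the root, called its \emph{stem}. To \emph{concatenate} two atoms, make the root of the second a child of the last stem vertex of the first, and join the stems. A path is an atom that equals its stem. We define random atoms of \emph{type} $r\in\{0,\dots,m\}$ and \emph{scale} $j\le J$.

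\begin{enumerate}[label=\textbf{A\arabic*}]
\item An atom of type $r<m$ and scale $0$ is a path on $s_0$ vertices.
\item An atom of type $m$ and scale $j$ is a path on $\lceil s_j\Delta_m/h\rceil$ vertices, concatenated with an atom of type $0$ and scale $j$.
\item For type $r<m$ and scale $j+1$, let $k:=M/\Delta_{r+1}\ge q^2$ and $g:=\Delta_{r+1}/\Delta_r\ge q$. Divide $\{1,\dots,M\}$ into $k$ equal intervals. Independently in each, choose $\sigma$ uniformly in its first half, and then $\tau$ uniformly in $(\sigma+g,\sigma+2g]$. These $k$ pairs form the \emph{skeleton}.

Take $M$ independent atoms of scale $j$, called \emph{parts}. For each pair, the parts $\sigma$, $\sigma+1$ and $\tau+1$ have type $r+1$ and are called \emph{sockets}, and the parts $\sigma+2,\dots,\tau$ have type $0$. All other parts are \emph{ordinary} and have type $r$.

Concatenate a \emph{buffer} path on $\ell:=\lceil s_j/h^2\rceil$ vertices to each end of each part. For each pair, concatenate the parts $\sigma+1,\dots,\tau$ into a \emph{branch}, and hang it from the last vertex of the lower buffer of part $\sigma$. Concatenate the remaining parts in order; they supply the stem.
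\end{enumerate}
By induction, an atom of type less than $m$ and scale $j$ has at most $(1+5j/h)s_j\le n$ vertices.

For $E,A\subseteq\mathcal L$, an atom \emph{fits in} $(E,A)$ if it has a labelling with the stem labels in $A$ and all other labels in $E$. Let $C:=100\cdot5^m$ and $\gamma_0^\pm:=0$. For $r\ge1$, let $\gamma_r^-:=5^{m-r}\eta\Delta_r$ and $\gamma_r^+:=C^r\eta\Delta_r$. These are all $o(1)$. Let $\rho_j:=(1+\eta)^{j-J}w_m/\log^4h$, so $\rho_0\le1/2$ and $\rho_J\le h^2$. The \emph{deficiency} of $(E,A)$ is
\begin{equation}\label{eq:def}
\df_{r,j}(E,A):=\max\Big\{0,\ 1-\gamma_r^--\frac{|E|+|A|}{\rho_js_j},\ 1+\gamma_r^+-\frac{|E|+w_r|A|}{\rho_js_j}\Big\}.
\end{equation}

\begin{lemma}\label{lem:fit}
For all $E,A\subseteq\mathcal L$, an atom of type $r$ and scale $j$ fits in $(E,A)$ with probability at most $\exp(-\lambda\df_{r,j}(E,A))$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
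An atom of type $0$ and scale $J$ always fits in $(\mathcal L,\mathcal L)$. By Lemma~\ref{lem:fit}, $2|\mathcal L|\ge\rho_Js_J\ge nh^{\omega_m/(\alpha_m+3)-o(1)}$. Finally, $\omega_m/(\alpha_m+3)\to\varphi$ as $m\to\infty$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:fit}}

We use induction on $j$. The vertices of a path from the root have distinct labels. So if an atom of type $r<m$ and scale $0$ fits, then $|A|\ge s_0$ and the deficiency is $0$. If an atom of type $m$ fits, then $(w_m-1)|A|\ge\gamma_m^+\rho_js_j$, and so $\df_{m,j}\le\df_{0,j}$. Thus type $m$ follows from type $0$ at the same scale.

Now let $r<m$ and $x:=\df_{r,j+1}(E,A)>0$. Let $w\in\{1,w_r\}$ be the coefficient of $|A|$ in a term of \eqref{eq:def} that attains the maximum. Let $U$ be the disjoint union of copies of $E$ and $A$. Stem labels are taken from the copy of $A$, and all others from the copy of $E$. Define a measure $\mu$ on $U$ by giving weight $1/(\rho_js_j)$ to the elements of $E$ and $w/(\rho_js_j)$ to those of $A$. Put
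\[
\dist(X,X'):=\mu(X\triangle X')/(1+\gamma_r^+),\qquad S(y):=\{y'\in U:y\succeq y'\}.
\]

Fix the skeleton. A \emph{list} assigns a pair $(E_i,A_i)$ of subsets of $U$ to each part $i$. Its \emph{regions} are $U_i:=E_i\cup A_i$. It \emph{holds} if every part fits in its pair. Its deficiency is $\sum_i\df_i$, where $\df_i$ is the deficiency of $(E_i,A_i)$ for part $i$. By induction, a list of deficiency at least $d$ holds with probability at most $e^{-\lambda d}$.

Each part has two \emph{classes} of vertices: its own stem, and the rest. All vertices in a class have the same ancestry relations with all buffers, and distinct classes have distinct relations. A \emph{marking} assigns an element of $U$ to each of the $2M$ buffers. It determines the following lists, in each of which the $2M$ sets are disjoint.
\begin{itemize}
\item The \emph{basic} list gives each class the labels, from the appropriate copy, whose relations with the marks in both directions are those of the class with the buffers. For a class $c$, let $W_c$ be the union of the basic regions of the other parts that lie below the vertices of $c$.
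\item For each $y\in U$ and each class $c$ there is a \emph{test} list. It is the basic list, except that each other part has its region intersected with $S(y)$ if it lies below $c$, and has $S(y)$ removed if not.
\item The \emph{trimmed} list keeps a label $y$ in the basic set of $c$ only if $\dist(S(y),W_c)\le2$.
\end{itemize}
A marking is \emph{$d$-good} if none of its lists of deficiency at least $d$ holds.

\begin{claim}\label{cl:marks}
Except with probability $2^{4h}e^{-\lambda d}$, every labelling of the atom in $(E,A)$ has a $d$-good marking that uses the label of one vertex of each buffer.
\end{claim}
\begin{proof}
Since $x>0$, we have $|U|\le2\rho_{j+1}s_{j+1}$. So a marking has at most $2^{3h}$ lists, and the expected number of markings that are not $d$-good is at most $|U|^{2M}2^{3h}e^{-\lambda d}$. A labelling supplies $\ell^{2M}$ distinct markings, and $(|U|/\ell)^{2M}\le h^{12M}\le2^h$. Apply Markov's inequality.
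\end{proof}

For a marking taken from a labelling, the basic list holds. Let $G$ be the number of non-socket parts in branches, so $M/\Delta_r\le G\le2M/\Delta_r$. Put $c_i:=1$ for these parts and $c_i:=1-\gamma_{r+1}^-$ for sockets. For ordinary parts, put $c_i:=1-\gamma_r^-$ in Case~1 below and $c_i:=1+\gamma_r^+$ in Case~2. By \eqref{eq:def}, every one of our lists satisfies $\mu(U_i)\ge c_i-\df_i$.

\medskip
\noindent\textbf{Case 1} ($r\ge1$ and the term with $\gamma_r^-$ attains the maximum)\textbf{.}
Here $\mu(U)\le M(1-\gamma_r^-)+\eta M-Mx$, while
\[
\textstyle\sum_ic_i\ge M(1-\gamma_r^-)+G\gamma_r^--3k\gamma_{r+1}^-\ge M(1-\gamma_r^-)+2\eta M .
\]
So every basic list has deficiency at least $Mx+\eta M$. Since $\lambda\eta M=h\log h$, Claim~\ref{cl:marks} gives the lemma.

\medskip
\noindent\textbf{Case 2} (the term with $\gamma_r^+$ attains the maximum, and $w=w_r$)\textbf{.}
Let $N:=5C^r+3\cdot5^m+3$ and $\delta:=N\eta M=o(1)$. We have $\mu(U)\le M(1+\gamma_r^+)+2\eta M-Mx$, and
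\[
\textstyle\sum_i|c_i-(1+\gamma_r^+)|=(G+3k)\gamma_r^++3k\gamma_{r+1}^-\le\delta-3\eta M .
\]
Therefore
\begin{equation}\label{eq:tight}
\textstyle\mu(U)\le\sum_ic_i+\delta-\eta M-Mx .
\end{equation}
If $x\ge2N\eta$, then every basic list has deficiency at least $Mx/2+\eta M$, and Claim~\ref{cl:marks} again suffices. So assume $x<2N\eta$. Call a labelling with an $\eta M$-good marking \emph{tight}. We show that, except with probability $e^{-k/4}$, the skeleton admits no tight labelling for any choice of the parts. This suffices, since $2^{4h}e^{-h\log h}+e^{-k/4}\le e^{-2N\lambda\eta}$.

Consider a tight labelling. By \eqref{eq:tight}, each of its lists that holds covers all of $U$ except measure $\delta$. Moreover, the basic regions satisfy $\sum_i|\dist(U_i,\varnothing)-1|=o(1)$. If $y$ labels a vertex of a class $c$, then the test list of $(y,c)$ holds, so $\dist(S(y),W_c)\le1+o(1)$. Hence the trimmed list holds too. Let $V_i$ be the union of the basic regions with index greater than $i$. For the stem class $c$ of part $i$, we have $W_c=V_i$ if the part is not in a branch, and $W_c=V_i\setminus V_\tau$ if it is in a branch ending at $\tau$.

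We may assume that some outcome has a tight labelling. Fix one as a \emph{reference}. Write $\Gamma_i$ for its sets $V_i$, and $\Omega$ for the complement of its trimmed regions, so $\mu(\Omega)\le\delta$. Define
\begin{align*}
\mathcal B_i&:=\{y\in A:\ |\dist(S(y),\varnothing)-(M-i)|\le3\text{ and }\dist(S(y),\Gamma_i)>9\},\\
\mathcal H_{\sigma,\tau}&:=\{y\in E:\ \dist(S(y),\Gamma_\sigma\setminus\Gamma_{\tau+1})\le27\}\qquad(g<\tau-\sigma\le2g).
\end{align*}
Each label lies in $O(1)$ of these sets.

If $y\in A\setminus\Omega$, then $S(y)$ is within distance $2$ of some $\Gamma_{i'}$. The first condition in $\mathcal B_i$ then forces $|i-i'|\le5$, so the second fails. Thus $\mathcal B_i\subseteq\Omega$. If $y\in E\setminus\Omega$, then $S(y)$ is within distance $2$ of $\varnothing$ or of some $\Gamma_{i'}\setminus\Gamma_{\tau'}$, where $\tau'$ ends a reference branch. Thus $\mathcal H_{\sigma,\tau}\subseteq\Omega$ unless $\tau$ is within $31$ of such a $\tau'$. This exception concerns $O(kg)=O(Mg/q)$ pairs.

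Call a set $X$ of labels \emph{poor} if $w_{r+1}|X|\le\gamma_{r+1}^+\rho_js_j/2$. By \eqref{eq:w}, the number of sets $\mathcal B_i$ that are not poor is
\[
O\big(\delta w_{r+1}/(w_r\gamma_{r+1}^+)\big)=O(M/\log h).
\]
The number of sets $\mathcal H_{\sigma,\tau}$ that are not poor is $O(\delta w_{r+1}/\gamma_{r+1}^++Mg/q)=O(Mg/\log h)$. Call a pair $(\sigma,\tau)$ poor if $\mathcal B_\sigma$, $\mathcal B_{\tau+1}$ and $\mathcal H_{\sigma,\tau}$ are all poor. A random skeleton has $O(k/\log h)$ pairs that are not poor, in expectation. By Hoeffding's inequality, at least $k/2$ of its pairs are poor except with probability $e^{-k/4}$.

Suppose that such a skeleton has a tight labelling, and consider its trimmed list. Let $(\sigma,\tau)$ be a poor pair. If $\dist(V_i,\Gamma_i)>11$ for some $i\in\{\sigma,\tau+1\}$, then $A_i\subseteq\mathcal B_i$. Otherwise $A_{\sigma+1}\subseteq\mathcal H_{\sigma,\tau}$. Either way, some socket $i$ of the pair has $A_i$ poor. The last term of \eqref{eq:def} then gives $\mu(U_i)\ge c_i+\gamma_{r+1}^+/2-\df_i$. Summing,
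\[
\textstyle\mu(U)\ge\sum_ic_i-\eta M+k\gamma_{r+1}^+/4=\sum_ic_i-\eta M+C^{r+1}\eta M/4 .
\]
Since $C^{r+1}/4>N$, this contradicts \eqref{eq:tight}. \qed

\section{The Upper Bound}

\subsection{Idea and Outline of the Proof}

We give each vertex $v$ an interval $I_v$, so that ancestry is inclusion. We then apply a permutation $\pi$, depending on the tree, and show that $\pi(I_v)$ has a short description. The universal poset consists of all sets that arise, ordered by inclusion.

Rounding intervals to relative precision $1/h$ wastes little space. It then takes $\log n$ bits to give one end, $\log h$ bits to give the order of magnitude, and $\log h$ bits to give the other end. This is the coefficient $2$ in~\cite{DKR}. Our permutation works on one base-$B$ digit at a time. It makes both ends round at that digit, and makes up the difference with a purse of coins. Inherited coins can be redistributed at each split, so a purse costs $1.6$ digits instead of $2$. We budget $1+\theta$ digits for it.

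However, the coins of a subtree reveal its order of magnitude to the vertices near it. If it is $\Delta$ orders smaller than its parent, this costs $\log_B\Delta$ digits. So we leave its leading $\kappa$ digits alone. The vertices that still see its coins are rare, so they need $\kappa$ fewer digits of precision. This saves $\theta\kappa$, which pays when $\kappa=\varphi\log_B\Delta$. The subtree itself pays an extra $(1-\theta)\kappa$. But it has skipped $\Delta$ orders, so it may be rounded more coarsely by $\log_B\Delta=\theta\kappa$ digits, saving $\theta^2\kappa$. These two amounts are equal.

\subsection{The Layout}

We reuse letters from Section 3. Let $t:=\log h$ and $K:=2\lceil\log^3t\rceil$. Let $\beta=2^b$ satisfy $t/K^2\le\beta<2t/K^2$, and put
\[
B:=2^\beta,\qquad D:=\lceil t/\beta\rceil+2K,\qquad L:=D+2,\qquad Q:=t^8 .
\]
Thus $D=\Theta(K^2)$, $D\beta=(1+o(1))t$, and $B$ exceeds every fixed power of $t$. A \emph{level} is an integer $i\ge0$. An \emph{$i$-cell} is an interval $[aB^i,(a+1)B^i)$ of integers, and \emph{digit $i$} is the coefficient of $B^i$ in base $B$.

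Fix a rooted tree with at most $n$ vertices. Its root is a \emph{head}. The \emph{spine} of a head $p$ is the path of descendants $v$ with $n_v>n_p/2$. The children of spine vertices that are off the spine are again heads, called the \emph{grains} of $p$. The \emph{order} of $p$ is $k(p):=\lfloor\log_Bn_p\rfloor$.

List the spine from the top, following each vertex by the grains that are its children. In this list of \emph{items}, a spine vertex has weight $1$ and a grain $u$ has weight $n_u$. The items occupy consecutive intervals of \emph{time} in $[0,n_p]$, with lengths equal to their weights. Every spine vertex starts before time $n_p/2$.

For a grain $u$ of $p$, let $\kappa(u):=\varphi\log_B(1+k(p)-k(u))$, and call $u$ \emph{deep} if $\kappa(u)>K$. In that case $k(p)-k(u)$ exceeds every fixed power of $D$. So a head $p$ has at most one deep ancestor $u$ (possibly $p$) with $k(u)-k(p)\le D$. Let $\kappa^*(p):=\kappa(u)$ if it has one, and $\kappa^*(p):=0$ otherwise. Define
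\[
d(p):=D-\theta\kappa^*(p)\ge2K-1,\qquad\lambda^*(p):=\max\{0,\lceil k(p)-d(p)\rceil\}.
\]

Time $0$ is a \emph{station} of $p$. The next station is the first time, at the end of an item, that is at least $B^{K+\lambda^*(p)}$. Each later station is the first such time that is at least $B^K$ times the previous station. We keep only the stations up to time $n_p/2$. There are at most $D$ of them.

\medskip
We next measure how rare a time $s$ is. A \emph{run} at $s$ is a real interval $[x,y]$ such that within distance $B^x$ of $s$ there is a grain of weight at least $B^y$, or there is a station and $n_p\ge B^y$. Its \emph{value} is $y-x-3$. A \emph{family} at $s$ is a set of runs at $s$ with disjoint interiors, and its value is the sum of their values. Runs of non-positive value may always be discarded. Suppose a family lies above $x$.
\begin{enumerate}[label=\textbf{R\arabic*}]
\item Truncating it to lie above $x'\ge x$ loses value at most $x'-x$.
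\item Moving it to a time within $3B^x$ of $s$ loses value at most $1$. Indeed, its $j$-th run starts at some $x_j\ge x+3(j-1)$, and it suffices to raise $x_j$ by $\log_B(1+3B^{x-x_j})$.
\end{enumerate}
For a grain $u$, consider the families at its starting time that lie above $\log_Bn_u$. Let $\Phi(u)$ be their maximum value. Let $\Psi(u)$ be the maximum of the value minus $(y-\log_Bn_u)/D$, where $y$ is the top of the family. The empty family counts as $0$ in both.

\begin{lemma}\label{lem:kraft}
For every head $p$, the sum $\Sigma:=\sum_un_uB^{\min\{\Phi(u),D\}}$ over its grains is at most $2n_p$.
\end{lemma}
\begin{proof}
Write $\Phi':=\min\{\Phi,D\}$, and regard stations as grains of weight $n_p$ with $\Phi=0$. Suppose $\Phi(u)>0$. Let $[x,y]$ be the lowest run of an optimal family, and let $u'$ be its witness. By \textbf{R1} and \textbf{R2},
\[
\Phi'(u)\le\log_B(n_{u'}/B^x)-2+\Phi'(u').
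\]
Fix $u'$ and an integer $a$. The grains $u$ with $2^a\le B^x<2^{a+1}$ have total weight at most $2^{a+3}$. So they contribute at most $8\min\{2^aB^D,\,n_{u'}B^{\Phi'(u')-2}\}$. Summing over $2^a\le n_{u'}$ gives $O(t)\,n_{u'}B^{\Phi'(u')-2}$. Hence $\Sigma\le n_p+O(t)B^{-2}(\Sigma+Dn_p)$.
\end{proof}

For the root $r$, let $\lambda(r):=\max\{0,k(r)-K+1\}\ge\lambda^*(r)$. For a grain $u$ of $p$, let
\[
\lambda(u):=\max\big\{\lambda^*(u),\ \min\{k(u)-K+1,\ \lceil k(u)-d(p)+\Phi(u)\rceil\}\big\}.
\]
Note that $\Phi(u)\le k(p)-k(u)$, and that $d(u)\ge d(p)$ unless $u$ is deep. It follows that
\begin{equation}\label{eq:mono}
k(u)-D\le\lambda^*(u)\le\lambda(u)\le\lambda^*(p).
\end{equation}

We give each head $p$ an interval $H_p$, recursively. Its items are placed in order, working inwards from one side of $H_p$. A spine vertex takes one integer, and a grain $u$ takes $H_u$. At each station after the first, we put down a \emph{marker} and change sides. The ends of $H_p$ and the markers of $p$ are the \emph{cuts} of $p$. We insert empty space to ensure the following.

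\begin{enumerate}[label=\textbf{L}]
\item The ends of $H_p$ are multiples of $B^{\lambda(p)}$, and the markers of $p$ are multiples of $B^{\lambda^*(p)}$. If the exponent $\lambda$ in question is positive, then the cut has its own empty \emph{margin} of length $B^{\lambda+4}$ on each side.
\end{enumerate}
By \eqref{eq:mono}, this can be done with $O(B^{\lambda+4})$ empty space per cut, and none when $\lambda=0$. The space needed to round the length of $H_p$ goes where the two sides meet. The interval of the root starts at $0$.

\begin{lemma}\label{lem:length}
$n_p\le|H_p|\le2n_p$ for every head $p$.
\end{lemma}
\begin{proof}
The ends of $H_p$ need $O(n_pB^{5-K})$ space. By Lemma~\ref{lem:kraft}, all other empty space totals at most $B^6\sum_un_uB^{-d(u)}$, summed over the heads $u$ in the subtree of $p$.

Each vertex lies below at most $h+1$ heads. Each deep head $u$ among them determines $\kappa^*$ for $O(t)$ of these heads, and the numbers $B^{\theta\kappa(u)}$ sum to $O(h)$. So the total is $O(th)B^{6-D}n_p=o(n_p)$.
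\end{proof}

Let $v$ be on the spine of $p$. Let $I_v$ be the interval that starts with the integer of $v$ and extends to the current cut on the opposite side (the last marker, or else the end of $H_p$). These are its \emph{moving end} and its \emph{fixed end}. It contains the later items and no earlier ones. So $u$ is an ancestor of $v$ if and only if $I_v\subseteq I_u$. Also $n_p/2<|I_v|\le2n_p$.

\medskip
Fix a level $i$. A head $u$ is \emph{large} if $k(u)\ge i+K$. A large head is
\begin{itemize}
\item \emph{closed} if $i<\lambda(u)$;
\item \emph{joined} if $i\ge\lambda(u)$ and $k(u)-i+\Psi(u)\ge\kappa(u)$;
\item otherwise \emph{blocked} if $H_u$ is within distance $B^{i+5}$ of a joined grain of the same head, and \emph{open} if not.
\end{itemize}
The root is closed whenever it is large. Open and blocked grains are deep. By \eqref{eq:mono}, every head that is not closed has order at most $i+D$. Moreover, if $i\ge\lambda^*(p)$, then every large grain of $p$ is joined. If a grain $u$ of $p$ is joined, then
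\begin{equation}\label{eq:joined}
k(u)-i+\Phi(u)\le d(p).
\end{equation}

\begin{lemma}\label{lem:blocked}
Each grain is blocked at $O(1)$ levels.
\end{lemma}
\begin{proof}
Let $u$ be blocked by $u'$ at level $i$. The margins around the cuts of their head are longer than $B^{i+5}$. So $u$ and $u'$ lie between the same stations, and are within time $B^{i+5}$ of each other. Their orders differ by at most $D$, so $|\kappa(u)-\kappa(u')|\le1$.

Take an optimal family for $\Psi(u')$. If $n_u\ge n_{u'}$, truncate it at $\log_Bn_u$ and move it to $u$. Otherwise, move it to $u$ and add the run $[\log_B(3n_u),\log_Bn_{u'}]$ if this has positive value. In both cases $k(u)+\Psi(u)\ge k(u')+\Psi(u')-O(1)$. Hence $\kappa(u)-O(1)\le k(u)-i+\Psi(u)<\kappa(u)$.
\end{proof}

Let $v$ be a spine vertex of $p$ starting at time $s$. A level $i\le k(p)-K$ is \emph{active} for $v$ if within time $B^{i+4}$ of $s$ there is a grain joined at level $i$, or there is a station and $i\ge\lambda^*(p)$. Let $\mathcal A$ be the set of active levels. Split $\mathcal A$ into \emph{groups} at the gaps longer than $3D^2$, and let $i_g$ be the top level of group $g$.

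\begin{lemma}\label{lem:active}
$\mathcal A$ is covered by $O(K)$ intervals of length $K$, and
\[
|\mathcal A|+\varphi\sum_g\log_B(1+k(p)-i_g)\le d(p)+O(K).
\]
\end{lemma}
\begin{proof}
Let $i_0:=\min\mathcal A$. Every family at $s$ above $i_0$ has value at most $d(p)+2$. This is immediate if $i_0\ge\lambda^*(p)$. Otherwise, truncate the family, move it to the joined grain witnessing $i_0$, and use \eqref{eq:joined}.

Cover $\mathcal A$ greedily by disjoint intervals $[i,i+K)$ with $i\in\mathcal A$. Each gives a run $[i+4,i+K]$ of value $K-7$. So there are $O(D/K)=O(K)$ intervals, and hence $O(K)$ groups. Truncate the runs of each group $g$ from above at $i_g+4$. The total value is still at least $|\mathcal A|-O(K)$.

If $k(p)-i_g\le3D^2$, then group $g$ contributes $O(1)$ to the sum. Otherwise $i_g$ is witnessed by a joined grain $u$. Move an optimal family for $\Psi(u)$ to $s$, and add the run $[i_g+4,\log_Bn_u]$. The added value is at least
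\[
\Psi(u)+k(u)-i_g-8\ge\kappa(u)-8\ge\varphi\log_B(1+k(p)-i_g)-9 .
\]
Since $\Phi(u)\le D$ and $\Psi(u)\ge0$, the added runs end below $i_g+D+1+D^2$, and so below the next group. All these runs therefore form one family, and the bound follows.
\end{proof}

\subsection{Routing the Coins}

In this subsection the level $i$ is fixed. Let $\mathcal C_i$ be the set of cuts of heads of order at least $\frac K2\lfloor2i/K\rfloor+K$. It includes the cuts of all large heads, and it is constant on \emph{windows} of $K/2$ consecutive levels.

An interval of length $B^{i+5}/2$ contains at most $t^2$ points of $\mathcal C_i$. To see this, note that a cut of a head of order greater than $i+D$ is isolated by its margins. The other heads involved each contain an end of the interval. They form two chains of length $O(t)$, and each has $O(D)$ cuts.

Split $\mathcal C_i$ into \emph{clusters} at the gaps of length at least $B^{i+3}$. A cluster has diameter at most $t^2B^{i+3}$. Its \emph{zone} consists of the points at distance less than $B^{i+3}/2$ from its convex hull. Let $N(x,r)$ count the points of $\mathcal C_i$ within distance $r$ of $x$. The \emph{centre} of a cluster is a point $c$ of its zone maximising $N(c,B^i)$. For a single cut we take the cut itself. The level $i$ is \emph{bad} for a point $x$ if $x$ is in a zone, at distance more than $2B^i$ from its centre.

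\begin{lemma}\label{lem:bad}
Each point has $O(\log t)$ bad levels in each window.
\end{lemma}
\begin{proof}
If $i$ is bad for $x$, then $t^2\ge N(x,B^{i+4})\ge N(x,B^i)+N(c,B^i)\ge\max\{2N(x,B^i),1\}$.
\end{proof}

A \emph{system} consists of a closed or open head, called its \emph{top}, and all heads reached from it through joined grains. The system is closed or open according to its top. The clusters containing the ends of an open top are \emph{pinned}.

Let $p$ be in a system. Its \emph{working cuts} are its own cuts and the ends of its joined grains. As the items are placed, the interval between the latest working cuts on the two sides shrinks from $H_p$ to nothing. These intervals are the \emph{chords} of $p$. Each step removes from one end either a joined grain (a \emph{split}) or a stretch between consecutive working cuts (a \emph{link}, possibly empty). The last chord is itself a link. A link is \emph{short} if its ends are in the same cluster, and \emph{long} otherwise. A chord is \emph{degenerate} if its ends are in the same cluster.

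A grain of $p$ that is the top of another system lies in a long link, at distance at least $B^{i+5}$ from the working cuts of $p$. This can only happen if $i<\lambda^*(p)$.

Take the designs and the set $Y$ from Lemma~\ref{lem:coins}. A \emph{roll} is a new copy of a design. We give each chord a \emph{purse} of coins, and each cluster containing a working cut a residue $f\in\mathbb Z_B$. We maintain that
\begin{equation}\label{eq:purse}
\text{the purse of a chord $[x,y)$ has total size congruent to $f(y)-f(x)$ modulo $B$.}
\end{equation}
The top of a system has an empty purse, and $f=0$ at its ends. Degenerate chords have empty purses. The steps are as follows.

\begin{enumerate}[label=\textbf{C\arabic*}]
\item Across a short link, the purse is passed on.
\item At a long link, the whole purse is \emph{deposited} at the start of the link. Suppose a non-degenerate chord follows. If the link ends at a marker and $i<\lambda^*(p)$, then the marker gets $f=0$ and the next purse is empty. Otherwise, open a full roll, deposit half of its coins at the end of the link, and let the other half be the next purse.
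\item At a split followed by a degenerate chord, the grain takes the purse.
\item At any other split of a closed system, bring the purse up to $\beta$ coins. Use a full roll if it is empty, and otherwise a half roll whose design is not present. Divide the coins of each roll equally between the grain and the next chord. If two rolls have just one coin each, the grain takes the older coin and the next chord takes the other.
\item At any other split of an open system, open a full roll. Give half to the grain and half to the next chord.
\end{enumerate}
In an open system, each half-roll in a purse is attached to the cluster at which it was created, and in \textbf{C5} it stays with the chord that keeps this end. Whenever a roll is opened, one new cluster appears, and \eqref{eq:purse} determines its residue. By Lemma~\ref{lem:coins}, we can choose the halves so that
\begin{equation}\label{eq:round}
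\text{digit $i$ of the centre lies in $f+Y$.}
\end{equation}
By \textbf{L}, \eqref{eq:round} also holds at the ends of closed tops and at the markers given $f=0$. So it holds at every working cluster that is not pinned.

In \textbf{C4}, the $\beta$ coins come from rolls in numbers $\beta/2,\beta/4,\dots,\beta/2^J,\beta/2^J$, newest first, for some $J\le b$ (or all from one roll). So \textbf{C4} is well defined, and each coin leaves the chords of $p$ within $b+2$ splits.

\begin{lemma}\label{lem:purse}
A purse contains coins from at most $b+1$ rolls. Given these rolls, it can be specified with $(1.6+o(1))\beta$ bits in a closed system. In an open system, $(2-e+o(1))\beta$ bits suffice, where $e$ is the number of pinned ends of the chord.
\end{lemma}
\begin{proof}
In a closed system, a non-empty purse has fractions $2^{-1},\dots,2^{-(J-1)}$ of half rolls, and either a fraction $2^{-J}$ of a full roll or one further coin. By \eqref{eq:ent}, this takes at most $\frac\beta2\sum_{j\ge1}\ent(2^{-j})+o(\beta)$ bits. In an open system, there is at most one half-roll for each end that is not pinned.
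\end{proof}

The deposits inside a chord consist of its purse and of whole rolls. Consequently,
\begin{equation}\label{eq:left}
\text{the deposits to the left of a working cluster have total size congruent to its residue $f$.}
\end{equation}
This follows by induction from \eqref{eq:purse}, once it holds at the tops. A top other than the root lies between the deposits of a long link of some $p$ with $i<\lambda^*(p)$. All cuts of $p$ then have $f=0$, and only whole rolls are deposited between the top and the current cut on the opposite side.

Each roll has a \emph{range} $R$. Suppose it is opened at a split of a chord $e$ of $p$, or at the link just before $e$. Follow the steps from $e$ until $b+3$ splits have been made or a long link is reached. If a marker is met (including as the new end of $e$), take $e$. Otherwise take the convex hull of the grains split off. Enlarge this interval by $B^{i+4}$ on both sides to obtain $R$.

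Deposits will be made within $B^{i+4}/2$ of the corresponding working cuts, so all coins of a roll are deposited in its range. A marker is met only if $i\ge\lambda^*(p)$, and then $|e|\ge n_p/2$. Hence
\[
B^{i+K}/2\le|R|\le B^{i+L}.
\]
A point lies in $O(bD)$ ranges of any one head, and in at most $t^2$ ranges altogether. For the second bound, the large heads within $B^{i+4}$ of the point form two chains. Each chain has $O(t)$ heads of order at most $i+D$. Of the remaining heads in a chain, the margins exclude all but the lowest.

\subsection{The Permutation}

Choose $i^*$ with $B^{i^*-4}\le n<B^{i^*-3}$. We define orderings $\Lambda_{i^*},\dots,\Lambda_0$ of the \emph{elements} $0,\dots,B^{i^*}-1$, starting from the natural order. Write $\pi_i(x)$ for the element in \emph{position} $x$ of $\Lambda_i$, counted from $0$. Layout coordinates are read as positions. Finally, $\pi:=\pi_0$.

Each roll of level $i$ will be an interval of elements, divided in order into its coins, where a coin of size $c$ takes $c$ consecutive $i$-cells. So a roll is a union of $(i+1)$-cells. We obtain $\Lambda_i$ from $\Lambda_{i+1}$ by removing the rolls and inserting their coins at the deposits.

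Thus $\Lambda_i$ is a concatenation of \emph{blocks}, namely the coins of level $i$ and the remaining $(i+1)$-cells. Each block is an increasing interval of elements, with length in $[B^{i+1},2B^{i+1})$. There is a fixed set $Z\ni0$ of $O(b\beta)$ residues that contains digit $i$ of every block boundary.

A deposit is inserted at a block boundary of $\Lambda_{i+1}$, at distance between $B^{i+2}$ and $4B^{i+2}$ from the hull of its cluster, on the side of its link. The rolls are placed so that the following hold, where $G_i:=2\beta B^{i+1}$.
\begin{enumerate}[label=\textbf{P\arabic*}]
\item A roll with range $R$ starts at the element $w+G_i$ and lies in $[w+G_i,w+2G_i)$. Here $w$ is a multiple of a power of two $\rho_R$ with $|R|/Q\le\rho_R\le|R|$.
\item In $\Lambda_{i+1}$, the roll lies strictly inside a block, in the middle third of $R$.
\item Rolls with ranges $R$ and $R'$ are at distance at least $\min\{|R|,|R'|\}/t^3$ in $\Lambda_{i+1}$.
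\end{enumerate}

Before justifying this, we record some consequences. The \emph{track} of a position $x=x_0$ is defined by letting $x_{j+1}$ be the position in $\Lambda_{j+1}$ of the first element, at or after position $x_j$ of $\Lambda_j$, that is not in a coin of level $j$. Tracks can equally be started at any level. Only the rolls whose ranges contain a point can move it. So $|x_{j+1}-x_j|\le QB^{j+1}/2$, and
\begin{equation}\label{eq:track}
|x_j-x|\le QB^j .
\end{equation}
For an interval $J$ of positions, let $J_j$ be the interval between the tracks of its ends. Then
\begin{equation}\label{eq:sum}
\one_{\pi_j(J_j)}=\one_{\pi_{j+1}(J_{j+1})}+\one_{X_j}-\one_{O_j},
\end{equation}
where $X_j$ is the set of elements of level-$j$ coins in $J_j$, and $O_j$ is the union of the level-$j$ rolls in $J_{j+1}$. A roll is \emph{relevant} to $J$ if it does not cancel in $\one_{X_j}-\one_{O_j}$. The range of a relevant roll contains an end of $J_{j+1}$.

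Now suppose that all levels above $i$ have been built. Let $J$ be an interval of length at most $B^{i+L}$ in $\Lambda_{i+1}$. Apply \eqref{eq:sum} for $L+1$ levels, after which the interval meets at most two blocks. Each level has at most $2t^2$ relevant rolls. So $\pi_{i+1}(J)$ is a union of at most $t^4$ intervals.

Place the rolls of level $i$ in order of non-increasing $|R|$. At most $2t^2$ earlier rolls lie in $R$, since their ranges contain an end of $R$. So the middle third of $R$ has a subinterval $J$ of length $\lfloor|R|/t^3\rfloor$ at distance at least $|R|/t^3$ from all of them. The set $\pi_{i+1}(J)$ contains an aligned dyadic interval $[w,w+\rho_R)$ with $\rho_R\ge|R|/Q\ge B^{i+3}$. By \textbf{P1} at level $i+1$, the cell $[w,w+B^{i+2})$ is in no roll of level $i+1$. It is therefore a block of $\Lambda_{i+1}$, and we place the roll in it. This gives \textbf{P1}--\textbf{P3}.

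\medskip
The next lemma shows that rolls are cheap to locate. Fix a position $x$. Let $\xi_j:=\pi_j(x_j)$, and let $z_j$ be digit $j$ of $\xi_j$. Call $z_j$ \emph{cheap} if it is within cyclic distance $2Q^2$ of $Z$. For an element $y$, let $y_j:=\pi_j^{-1}(y)$. Say that $y$ is \emph{tied to $x$ at level $j$} if some power of two $\rho\in[B^j,B^{j+L}]$ satisfies
\[
y\bmod\rho<4\beta B^j\qquad\text{and}\qquad|y_j-x|\le2Q\rho+2QB^j .
\]

\begin{lemma}\label{lem:tied}
Suppose that $y$ is tied to $x$ at level $j$.
\begin{enumerate}[label=\upshape(\alph*)]
\item It is tied to $x$ at level $j+1$, with $QB^{j+1}/2$ to spare in the second inequality.
\item Given $z_j$, digit $j$ of $y$ can be specified with $O(\log t)$ bits.
\item If none of $z_{j+1},\dots,z_{j+L+1}$ is cheap, then $y$ and $\xi_{j+L+1}$ are in the same $(j+L+1)$-cell.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) If $y$ is in no roll of level $j$, then it moves by at most $QB^{j+1}$, and we use $\max\{\rho,B^{j+1}\}$.

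Suppose that $y$ is in a roll of level $j$ with range $R$. Then $y\bmod2G_j\ge G_j$, which forces $\rho\le G_j$. So $x$ and $x_{j+1}$ are within $Q^2B^{j+1}$ of the deposit containing $y$. Hence $|y_{j+1}-x|\le2|R|$, and by \textbf{P1} we can use $\rho_R$. Since the deposit is at a block boundary of $\Lambda_{j+1}$, the digit $z_{j+1}$ is cheap in this case.

(b) Specify $\rho$, and put $\rho':=\rho/B^j$. If $\rho'\ge B$, then the digit is less than $4\beta$. Otherwise it is less than $4\beta$ modulo $\rho'$. Walking from $y_j$ towards $x_j$, we reach $x_j$ or the end of a block within $5Q\rho$ positions. So the digit is within cyclic distance $6Q\rho'$ of $Z\cup\{z_j\}$. This leaves $t^{O(1)}$ possibilities.

(c) By the proof of (a), $y$ is in no roll of levels $j,\dots,j'$, where $j':=j+L$. So it is tied at level $j'$ with $\rho=B^{j'}$, and $|y_{j'}-x_{j'}|\le5QB^{j'}$. Since $z_{j'}$ is not cheap, $y$ and $\xi_{j'}$ are in the same block and the same $(j'+1)$-cell. This cell is in no roll of level $j'$, so $\xi_{j'+1}=\xi_{j'}$.
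\end{proof}

\subsection{Counting the Sets}

Fix a vertex $v$ on the spine of $p$. Let $k:=k(p)$ and $J:=I_v$. Let $x$ be the moving end and $x'$ the fixed end. Define $\xi_j,z_j$ from $x$, and $z_j'$ from $x'$, as above. An \emph{event} is a level that is active for $v$ or lies in $[\lambda^*(p),k+1]$. By Lemma~\ref{lem:active}, there are $O(D)$ events, and they meet $O(K)$ windows.

\begin{lemma}\label{lem:relevant}
Let $j\le k+1$.
\begin{enumerate}[label=\upshape(\alph*)]
\item Only $\polylog(t)$ rolls of level $j$ are relevant, and $O(b)$ of them have coins in $J_j$.
\item If $j<\lambda^*(p)$, then no range of level $j$ contains $x'$. So $x'_{j+1}=x'$ and $z_j'=0$.
\item If $j$ is not an event, then no roll of level $j$ is relevant, and neither end of $J_j$ is in a deposit.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Suppose $p$ is in a system. Then $J$ consists of part of a link and the following chord $e$, if there is one. Rolls opened within $e$, or in other systems inside $J$, cancel. All other coins in $J_j$ belong to the purse of $e$ or to the two deposits of the link. If $p$ is in no system, then $H_p$ contains no working cuts in its interior and $J_j$ meets at most two deposits. In both cases $O(b)$ relevant rolls have coins in $J_j$.

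Any other relevant roll lies in $J_{j+1}$. There are $O(bD)$ such rolls of $p$ itself. By \textbf{P2}, the rest belong to ancestors of $p$, and each has a range containing the grain of that ancestor that contains $p$. By \textbf{P3}, at most one has $|R|>t^3|J_{j+1}|$. The others have $|R|=O(t^3n_p)$. So they come from $O(\log t)$ ancestors, each contributing $O(bD)$ rolls.

(b) By \eqref{eq:mono}, every ancestor head $u$ of $p$, including $p$, has $j<\lambda^*(u)$. So their ranges are enlarged hulls of joined grains and short links. By \textbf{L}, these avoid the cuts of $p$, and the ranges of proper ancestors avoid $H_p$. The margins also keep the ranges of all other heads away from $x'$.

(c) Here $j<\lambda^*(p)$ and $j$ is not active. So $x$ is more than $B^{j+4}$ from both ends of its link, and lies between its deposits. Rolls of $p$ opened earlier lie outside $J$ together with their coins. Rolls of $p$ opened later lie inside $J$ together with their coins. The same is true of the systems of the earlier and later grains.
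\end{proof}

An event $j$ is \emph{regular} if $p$ is in a system at level $j$, and $j$ is bad for neither $x$ nor $x'$. There are $O(K\log t)$ irregular events. Indeed, $p$ is not large at $K+1$ of the events, and Lemma~\ref{lem:bad} bounds the bad levels. If $p$ is large but in no system, then its unique deep ancestor within $D$ orders is blocked, and Lemma~\ref{lem:blocked} applies.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
We describe $\pi(J)$ with $\log n+(\varphi+o(1))t$ bits. By \eqref{eq:sum}, it is determined by the terms $\one_{X_j}-\one_{O_j}$ for $j\le k+1$, together with $\pi_{k+2}(J_{k+2})$. The last set is a union of at most two intervals, since $|J_{k+2}|<B^{k+3}$.

Call the first element of a relevant roll of level $j$ an \emph{anchor born at level $j$}. Call the first elements of the two final intervals anchors born at level $k+1$. There are $\polylog(t)$ anchors. An anchor born at level $j$ is tied at level $j+1$ to one of the ends of $J$, by \textbf{P1}, \textbf{P2} and \eqref{eq:track}. By Lemma~\ref{lem:relevant}(b), this end is $x$ if $j<\lambda^*(p)$. At level $k+2$ every anchor is tied to $x$, because $|x-x'|\le2B^{k+1}$ and there is room to spare, both at birth and in Lemma~\ref{lem:tied}(a).

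The description begins with $k$, $\lambda^*(p)$, the side of the moving end, and the active levels. Giving the top of each group and then the gaps within it, this takes
\begin{equation}\label{eq:header}
t+\sum_g\log(1+k-i_g)+\polylog(t)
\end{equation}
bits. The rest is written level by level, from level $0$ upwards.

\medskip
\noindent\textbf{Events.} At an event $j$, we write $z_j$ and $z_j'$. We write the design of each relevant roll, whether it lies in $J_{j+1}$, and which of its coins lie in $J_j$. If an end of $J_j$ is in a deposit, we say which $j$-cell of which coin contains it.

The data up to level $j$ determine $x_{j+1}$ modulo $B^{j+1}$. This residue is $0$ if $x_j$ is in a deposit, and is $z_jB^j+(x_j\bmod B^j)$ otherwise. The same holds for $x'$. Thus the partial coins are determined exactly. At level $k+1$ we also write, with $O(\log t)$ bits, how many $(k+2)$-cells each final interval meets. Given the anchors, this determines $\pi(J)$.

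By Lemma~\ref{lem:relevant}(a), an irregular event takes $O(b\beta)$ bits. So all irregular events take $O(K\beta\log^2t)=o(t)$ bits.

Consider a regular event $j$. Neither end is in a deposit. Suppose an end is within $2B^j$ of the centre of a working cluster that is not pinned. Passing from $\Lambda_j$ to $\Lambda_{j+1}$ removes the deposits to its left and inserts whole $(j+1)$-cells. By \eqref{eq:round}, \eqref{eq:left} and \eqref{eq:track}, its digit ($z_j$ or $z'_j$) is then within $2Q$ of $Y$, and takes $o(\beta)$ bits. This applies to $x'$ unless its cluster is pinned. There are two cases for $x$.

\smallskip
\noindent\textbf{Case 1} ($x$ is in the zone of an end of its link)\textbf{.} Then $j$ is active, and $x$ is within $2B^j$ of the centre. The coins of relevant rolls in $J_j$ form the purse of a chord with ends in the same clusters as $J$. By Lemma~\ref{lem:purse}, the level takes $(1.6+o(1))\beta$ bits in a closed system, and $(2+o(1))\beta$ bits in an open one.

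\smallskip
\noindent\textbf{Case 2} (otherwise)\textbf{.} Then $x$ lies between the deposits of a long link, and no relevant roll has coins in $J_j$. The level takes $(1+o(1))\beta$ bits, plus $\beta$ if the cluster of $x'$ is pinned.

\smallskip
All but $K$ of the levels at which the cluster of $x'$ is pinned are active. To see this, let $j$ be the least such level. Then $j\ge\lambda^*(p)$, and $x'$ is within $B^{j+4}/2$ of the end of $H_p$ on its own side. If $x'$ is a marker, created at time $s_1$, then items of weight at least $s_1/2$ lie on that side, so $s_1\le B^{j+4}$. Whether or not $x'$ is a marker, the definition of stations shows that $v$ starts before time $B^{j+K+4}$. So the station at time $0$ makes every level from $j+K$ to $k-K$ active.

The head $p$ is in an open system at no more than $\kappa^*(p)$ levels. Since $0.6<\theta$, the cost of all events exceeds $\beta$ bits per level by at most
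\begin{equation}\label{eq:excess}
\big(\theta|\mathcal A|+(1-\theta)\kappa^*(p)\big)\beta+o(t).
\end{equation}

\medskip
\noindent\textbf{Other levels and anchors.} A level $j$ is \emph{marked} if it is an event, or if some anchor born below $j$ is not in the $j$-cell of $\xi_j$. Let $j_1$ be the first unmarked level above $k+1$. All anchors share their digits from $j_1$ onwards, and we write these with $\beta$ bits each.

Consider the levels below $j_1$. At an unmarked level we write only $z_j$, which is also digit $j$ of every earlier anchor. By Lemma~\ref{lem:relevant}(c), an unmarked level is followed by an unmarked level or an event. At a marked level, we specify digit $j$ of every earlier anchor by Lemma~\ref{lem:tied}(b), and say whether the next level is marked. This overhead is some $\gamma=\polylog(t)$ bits. At a marked level that is not an event, we also write $z_j$. We use $O(\log t)$ bits if it is cheap and $\beta$ bits otherwise, with a flag included in $\gamma$.

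Every maximal interval of marked levels starts with an event. By Lemma~\ref{lem:tied}(c), each marked level $j<j_1$ therefore has, in $[j-L-2,j]$, an event or a marked level with a cheap digit. Charge its overhead to that level. The events receive $\polylog(t)$ bits in total. Any other charged level receives at most $(L+3)\gamma$ bits, and saves $\beta-O(\log t)$ bits, which is more.

\medskip
\noindent\textbf{The total.} The basic cost of $\beta$ bits per level is $i^*\beta\le\log n+4\beta$. Add \eqref{eq:header} and \eqref{eq:excess}, and apply Lemma~\ref{lem:active} multiplied by $\theta\beta$. The length is at most
\[
\log n+t+\big(\theta d(p)+(1-\theta)\kappa^*(p)\big)\beta+o(t)=\log n+t+\theta D\beta+o(t)=\log n+(\varphi+o(1))t,
\]
where the first equality uses $\theta^2=1-\theta$.

The description is read without reference to the tree. So, over all trees with at most $n$ vertices, only $nh^{\varphi+o(1)}$ sets $\pi(I_v)$ arise. Within each tree, $u$ is an ancestor of $v$ if and only if $\pi(I_u)\supseteq\pi(I_v)$. These sets, ordered by inclusion, form the required poset.
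\end{proof}

\section{Lower-Order Terms}

The comparability graph of our poset contains the comparability graph of every $n$-vertex rooted tree as an induced subgraph, and has $n(\log n)^{\varphi+o(1)}$ vertices. Both of our proofs lose a factor $(\log n)^{o(1)}$. The lower bound uses a fixed number of types, and the upper bound spends extra bits on irregular levels. We do not know whether either loss is necessary.

\begin{problem}
Are $a^*(n)$ and $a(n)$ both $\Theta(n(\log n)^\varphi)$?
\end{problem}

\begin{thebibliography}{99}
\bibitem{AAKMR} S.~Abiteboul, S.~Alstrup, H.~Kaplan, T.~Milo and T.~Rauhe. Compact labeling scheme for ancestor queries. \emph{SIAM J. Comput.} 35, 2006.
\bibitem{ABR} S.~Alstrup, P.~Bille and T.~Rauhe. Labeling schemes for small distances in trees. \emph{SIAM J. Discrete Math.} 19, 2005.
\bibitem{ADK} S.~Alstrup, S.~Dahlgaard and M.~B.~T. Knudsen. Optimal induced universal graphs and adjacency labeling for trees. \emph{J. ACM} 64, 2017.
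\bibitem{BPP} J.~Becker, K.~Panagiotou and M.~Pasch. Improved universal graphs for trees. arXiv:2602.11840, 2026.
\bibitem{CG} F.~Chung and R.~Graham. On universal graphs for spanning trees. \emph{J. London Math. Soc.} 27, 1983.
\bibitem{DKR} S.~Dahlgaard, M.~B.~T. Knudsen and N.~Rotbart. A simple and optimal ancestry labeling scheme for trees. \emph{ICALP}, 2015. arXiv:1407.5011.
\bibitem{ER} P.~Erd\H{o}s and A.~R\'enyi. Probabilistic methods in group theory. \emph{J. Analyse Math.} 14, 1965.
\bibitem{FK} P.~Fraigniaud and A.~Korman. An optimal ancestry labeling scheme with applications to XML trees and universal posets. \emph{J. ACM} 63, 2016. arXiv:1611.02589.
\bibitem{GJL} P.~Gawrychowski, W.~Janczewski and J.~{\L}opusza\'nski. Shorter labels for routing in trees. \emph{SODA}, 2021. arXiv:2003.06691.
\bibitem{KT} D.~Kane and T.~Tao. A bound on partitioning clusters. \emph{Electron. J. Combin.} 24, 2017. arXiv:1702.00912.
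\bibitem{KNR} S.~Kannan, M.~Naor and S.~Rudich. Implicit representation of graphs. \emph{SIAM J. Discrete Math.} 5, 1992.
\bibitem{KKKW} N.~Kaul, J.~Kim, M.~Kim and D.~R. Wood. On universal graphs for trees and tree-like graphs. arXiv preprint, 2025.
\bibitem{Li} H.~Li. A tight second-order lower bound for routing labels in trees. arXiv:2610.00310, 2026.
\bibitem{TZ} M.~Thorup and U.~Zwick. Compact routing schemes. \emph{SPAA}, 2001.
\end{thebibliography}
\end{document}
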